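# A proof of the Anstee–Frankl–Füredi–Pach conjecture on forbidden submatrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a fixed $(0,1)$-matrix with $k$ rows. We prove that an $m$-rowed $(0,1)$-matrix with distinct columns and no submatrix equal to $F$ has $O(m^k)$ columns. This was conjectured by Anstee and Füredi (1986) and by Frankl, Füredi and Pach (1987). The previous general bounds were $m^{2+o(1)}$ for $k=2$ and $m^{5k/3-1+o(1)}$ for $k\ge3$.

## 1. Introduction

A $(0,1)$-matrix is *simple* if its columns are distinct. For a $k\times\ell$ $(0,1)$-matrix $F$, let $\mathrm{fs}(m,F)$ be the largest number of columns in a simple $m$-rowed matrix from which $F$ cannot be obtained by deleting rows and columns. The order of rows and columns matters, and zeros must match as well as ones.

Anstee and Füredi [3] and Frankl, Füredi and Pach [6] conjectured that $\mathrm{fs}(m,F)=O(m^k)$ for every fixed $F$. The following general bounds were known.

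- Frankl, Füredi and Pach [6] proved $O(m^{2k-1})$.
- Anstee [1] proved $O(m^{2k-1-\varepsilon})$ with $\varepsilon=(k-1)/(13\log_2\ell)$.
- Méroueh [10] proved $m^{2+o(1)}$ for $k=2$ and $m^{5k/3-1+o(1)}$ for $k\ge3$, and indicated small improvements of the exponent for particular $k$.

Special matrices $F$ were treated in [2, 3]. To my knowledge, the conjecture was open for every $k\ge2$. We prove it in full.

**Theorem 1.** For all $k,\ell\ge1$ there is a constant $C$ such that $\mathrm{fs}(m,F)\le Cm^k$ for every $k\times\ell$ $(0,1)$-matrix $F$ and every $m\ge1$.

The exponent is best possible, because the columns with exactly $k$ ones avoid the all-ones $k\times2$ matrix.

We deduce Theorem 1 from a piecewise version of the Sauer–Shelah lemma. Consider a sequence of columns $a_1,\dots,a_N\in\{0,1\}^m$, with repetitions allowed. We call the indices *times*. An interval $I$ of times *shatters* a set $R$ of rows if $\{a_\tau|_R:\tau\in I\}=\{0,1\}^R$. The sequence is a *$(k,\ell)$-sequence* if, for every $k$-set $R$ of rows, the times can be partitioned into at most $\ell$ intervals, none of which shatters $R$. The partition may depend on $R$.

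**Theorem 2.** For fixed $k,\ell\ge1$, a $(k,\ell)$-sequence on $m$ rows has $O(m^k)$ distinct columns.

The proof is by contradiction, and we do not compute the constant. A short separate argument gives an explicit bound that is linear in $\ell$, at the cost of a logarithm.

**Theorem 3.** Let $m\ge k$ and $M=\binom mk$. Every $k\times\ell$ $(0,1)$-matrix $F$ satisfies
$$\mathrm{fs}(m,F)\le \ell\left(\sum_{i=0}^k\binom mi+2^{k+1}M\lceil\log_2M\rceil\right).$$

### Method

The starting point is the *standard decomposition* that Peaslee, Sali and Yan [11], following Dillon and Sali [5], use for unordered multivalued configurations. They assign a rare pattern to each pair of rows and *mark* the columns that show it. They then prove that a large unmarked part must be structured, and compare that structure with the supply of marks.

Here the assigned pattern changes each time a mark is placed, so the unmarked columns form a $(k,\ell)$-sequence. The resulting intervals are closely related to the "contributions" of [2, 10].

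The structural step needs a new argument. Suppose an extremal sequence has $n\gg m^k$ distinct columns. Random sampling of rows, in the spirit of Clarkson and Shor [4] and Haussler [8], groups the columns into clusters of bounded Hamming radius. We use such clusters to build $\Omega(n)$ subcubes, one dimension at a time. Small clusters supply a row whose value alternates many times. Large clusters supply stars, by a simple sunflower-type argument. The final family of subcubes requires $\Omega(n)$ changes of assigned pattern, while only $O(m^k)$ are available.

## 2. Marks

**Theorem 2 implies Theorem 1.** Let $F_1,\dots,F_\ell$ be the columns of $F$, and take a simple matrix avoiding $F$. For each $k$-set $R$ of rows, scan the columns from left to right. When $j$ marks have been placed at $R$, give the next mark to the next column whose restriction to $R$ equals $F_{j+1}$.

At most $\ell-1$ marks are placed at $R$, since $\ell$ marks would exhibit $F$. So at most $(\ell-1)\binom mk$ columns are marked. The marks at $R$ divide the unmarked columns into at most $\ell$ intervals, and the $j$th interval omits the pattern $F_j$ on $R$. Hence the unmarked columns form a $(k,\ell)$-sequence, and there are $O(m^k)$ of them. ∎

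A *cut* is a position between consecutive times $\tau$ and $\tau+1$. It is *inside* an interval if the interval contains both times. In a $(k,\ell)$-sequence we fix, for each $k$-set $R$, a set $P_R$ of at most $\ell-1$ cuts defining its partition. Every interval that shatters $R$ has a cut of $P_R$ inside it.

We use two standard facts about finite families of intervals. Both follow from a greedy scan.

- **Piercing.** If there are no $L$ pairwise disjoint intervals, then some set of at most $L-1$ times meets all the intervals.
- **Thinning.** If every time lies in at most $b$ intervals, then the family splits into $b$ subfamilies of pairwise disjoint intervals.

## 3. Tools

Let $Z$ be a set of rows. A *cube* on $Z$ with *free rows* $S\subseteq Z$ is the set of all vectors in $\{0,1\}^Z$ having prescribed values on $Z\setminus S$. Its dimension is $|S|$, and a cube of dimension one is an *edge*. For a vector or cube $\sigma$, we write $\sigma^U$ for the result of flipping the rows in $U$, and $\sigma^h$ for $\sigma^{\{h\}}$. A *$\rho$-random* subset contains each element independently with probability $\rho$.

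### 3.1 VC-dimension

The VC-dimension of $\mathcal A\subseteq\{0,1\}^Z$ is the largest size of a set $R$ with $\mathcal A|_R=\{0,1\}^R$. We quote two results about a family $\mathcal A$ of VC-dimension at most $d$.

- It has at most $\sum_{i\le d}\binom{|Z|}i$ members (Sauer [12], Shelah [13]).
- It contains at most $d|\mathcal A|$ edges (Haussler, Littlestone and Warmuth [9]).

Part (c) of the next lemma is the averaging argument behind Haussler's packing lemma [8].

**Lemma 4.** Let $\mathcal A\subseteq\{0,1\}^Z$ have VC-dimension at most $d$, where $d\ge1$. Let $Y\subseteq Z$ be $\rho$-random, where $0<\rho<1$.

(a) $\mathcal A$ contains at most $d^j|\mathcal A|$ cubes of dimension $j$.

(b) Let $K_j(Y)$ count the pairs $(U,\kappa)$ where $U$ is a $j$-subset of $Z\setminus Y$ and $\kappa\subseteq\mathcal A|_{Y\cup U}$ is a cube with free rows $U$. Then
$$\mathbb E K_j(Y)\le(d/\rho)^j\,\mathbb E\big|\mathcal A|_Y\big|.$$

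(c) For $u\in\mathcal A$, let $c(u)$ be the coordinatewise majority of the members of $\mathcal A$ that agree with $u$ on $Y$, with ties resolved as $0$. Then, in Hamming distance,
$$\mathbb E\sum_{u\in\mathcal A}\mathrm{dist}(u,c(u))\le d|\mathcal A|/\rho.$$

(d) The vectors within distance $b$ of $\mathcal A$ form a family of VC-dimension less than $(b+1)(d+1)$.

*Proof.* (a) The cubes in $\mathcal A$ with given free rows $S$ correspond to a subfamily of $\mathcal A|_{Z\setminus S}$, which has VC-dimension at most $d$. Each cube of dimension $j+1$ is an edge of such a subfamily with $|S|=j$. Apply the edge bound and induct on $j$.

(b) For a fixed $j$-set $U$ and any function $\varphi$,
$$\mathbb E\big[1_{U\cap Y=\emptyset}\,\varphi(Y\cup U)\big]=\left(\frac{1-\rho}{\rho}\right)^j\mathbb E\big[1_{U\subseteq Y}\,\varphi(Y)\big].\tag{1}$$
Thus $\mathbb EK_j(Y)$ is at most $\rho^{-j}$ times the expected number of $j$-dimensional cubes in $\mathcal A|_Y$. Apply (a).

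(c) For a vector $v$ on a subset of $Z$, let $\mu(v)$ be the number of members of $\mathcal A$ restricting to $v$. Give an edge $\{v,v'\}$ the weight $\min(\mu(v),\mu(v'))$.

Rows in $Y$ contribute nothing to the sum of distances. A row $y\notin Y$ contributes the total weight of the edges of $\mathcal A|_{Y\cup\{y\}}$ with free row $y$. By (1), the expected sum is at most $1/\rho$ times the expected total edge weight of $\mathcal A|_Y$. Applying the edge bound to each level set of $\mu$, that total weight is at most
$$\sum_{i\ge1}d\,\big|\{v\in\mathcal A|_Y:\mu(v)\ge i\}\big|=d|\mathcal A|.$$

(d) Split any $(b+1)(d+1)$ rows into $b+1$ groups of size $d+1$. On each group choose a pattern omitted by $\mathcal A$. The combined pattern differs from every member of $\mathcal A$ in at least $b+1$ rows. ∎

### 3.2 Counting with cuts

**Lemma 5.** Let $W$ be a finite set. For each $y\in W$, let $P_y$ be a set of at most $b$ cuts. These divide the times into *phases of $y$*, and each phase is given a value $0$ or $1$. Put $P=\bigcup_yP_y$.

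Let $\mathcal U\subseteq\{0,1\}^W$. Suppose each $u\in\mathcal U$ has $\nu_u$ pairwise disjoint nonempty intervals, and that whenever one of them lies in a phase of $y$, that phase has value $u_y$.

(a) If each of these intervals has a cut of $P$ inside it, then $\sum_u\nu_u\le|P|+2b|\mathcal U|$.

(b) If $\nu_u>2b$ for all $u$, then $|\mathcal U|\le2|P|+1$.

*Proof.* (a) Say that a set $Q$ of cuts *serves* $\mathcal V\subseteq\mathcal U$ if every interval of every member of $\mathcal V$ has a cut of $Q$ inside it. We show by induction on $|\mathcal V|\ge1$ that this implies
$$\sum_{u\in\mathcal V}\nu_u\le|Q|+2b(|\mathcal V|-1).\tag{2}$$
For a single vector, (2) holds because its intervals are disjoint.

Otherwise choose a row $y$ that is not constant on $\mathcal V$, and split $\mathcal V$ into $\mathcal V_0,\mathcal V_1$ by the value in row $y$. Let $Q_i$ consist of the cuts of $Q$ inside phases of $y$ of value $i$. Then $Q_0$ and $Q_1$ are disjoint.

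An interval of a member of $\mathcal V_i$ either has a cut of $P_y$ inside it or lies in a phase of value $i$. So $Q_i\cup P_y$ serves $\mathcal V_i$. By induction,
$$\sum_{u\in\mathcal V}\nu_u\le\sum_{i=0}^1\big(|Q_i|+b+2b(|\mathcal V_i|-1)\big)\le|Q|+2b(|\mathcal V|-1).$$
This proves (2). Taking $Q=P$ gives (a).

(b) The cuts of $P$ divide the times into at most $|P|+1$ parts. If an interval of $u$ lies in one part, that part determines every coordinate of $u$. So at most $|P|+1$ vectors have such an interval. By (a), the set $\mathcal V$ of remaining vectors satisfies $(2b+1)|\mathcal V|\le|P|+2b|\mathcal V|$. Hence $|\mathcal V|\le|P|$. ∎

### 3.3 Appearance in an interval

Fix a $(k,\ell)$-sequence $(a_\tau)$ on $m$ rows, and let $Z\subseteq[m]$.

A vector $z\in\{0,1\}^Z$ *appears* in an interval $I$ if, for every $R\subseteq Z$ with $|R|\le k$, some $\tau\in I$ satisfies $a_\tau|_R=z|_R$. The time $\tau$ may depend on $R$.

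The vector *$L$-appears* in $I$ if, whenever $I$ is partitioned into at most $L$ intervals, it appears in one of them. A cube appears, or $L$-appears, if each of its vectors does.

Thus $1$-appearance is appearance, and $a_\tau$ $L$-appears in $\{\tau\}$ for every $L$. The property of $L$-appearance is preserved by enlarging $I$, by decreasing $L$, and by restricting to fewer rows. If a cube of dimension $k$ appears in $I$, then $I$ shatters its free rows.

**Lemma 6.** Let $\gamma$ be a cube on $Z$ of dimension at most $k$, and let $H\subseteq Z$ be a set of rows that are not free in $\gamma$.

(a) If $|H|>kL$ and $\gamma^h$ $L$-appears in $I$ for every $h\in H$, then $\gamma$ $L$-appears in $I$.

(b) Suppose each $h\in H$ has an interval $I_h$ in which $\gamma^h$ $2L$-appears but $\gamma$ does not $L$-appear. Then every time lies in $I_h$ for at most $2^{k+1}kL$ rows $h$.

*Proof.* (a) Fix $z\in\gamma$ and a partition of $I$ into at most $L$ intervals. In some part, $z^h$ appears for at least $k+1$ rows $h$. Any set $R$ of at most $k$ rows omits one of these $h$, and then $z^h|_R=z|_R$. So $z$ appears in that part.

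(b) Suppose a time $\tau$ lies in $I_h$ for more than $2^{k+1}kL$ rows $h$. For each such $h$, choose $z\in\gamma$ that does not $L$-appear in $I_h$. Split $I_h$ into its times $\le\tau$ and its times $>\tau$. The vector $z^h$ $L$-appears in one of these two sides, since otherwise two bad partitions would combine to contradict $2L$-appearance.

By pigeonhole, more than $kL$ rows $h$ give the same $z$ and the same side. Their intervals on that side are nested. By (a), applied to $\{z\}$, the vector $z$ $L$-appears in the largest of them. It therefore $L$-appears in the corresponding $I_h$, contrary to its choice. ∎

**Lemma 7.** Let $S\subseteq Z$ with $|S|=k-1$, and let $\Gamma$ be a set of cubes on $Z$ with free rows $S$. Suppose each $\gamma\in\Gamma$ appears in each of $\nu_\gamma$ pairwise disjoint intervals.

(a) If each of these intervals shatters $S\cup\{y\}$ for some $y\in Z\setminus S$, then $\sum_\gamma\nu_\gamma\le\ell m+2\ell|\Gamma|$.

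(b) If $\nu_\gamma\ge2\ell$ for all $\gamma$, then $|\Gamma|\le2\ell m+1$.

*Proof.* Take $W=Z\setminus S$, $P_y=P_{S\cup\{y\}}$ and $b=\ell-1$. View the cubes as vectors on $W$.

Each phase of $y$ omits some pattern $\pi$ on $S\cup\{y\}$. Give the phase the value $1-\pi_y$. If $\gamma$ appears within this phase, then every pattern on $S\cup\{y\}$ with $y$-entry $\gamma_y$ occurs there. Hence $\gamma_y=1-\pi_y$. Both claims now follow from Lemma 5, since $|P|\le\ell m$. ∎

## 4. Setting up the contradiction

Fix $k$ and $\ell$, and put
$$L_s=2\ell\cdot4^{k-s}\quad(0\le s\le k),\qquad g(m)=\sum_{i=0}^k\binom mi.$$
Let $f(m)$ be the largest number of distinct columns in a $(k,\ell)$-sequence on $m$ rows, with $f(0)=1$.

Suppose Theorem 2 fails, so that $f/g$ is unbounded. Let $\mathcal M$ be the set of $m$ such that $f(m)/g(m)\ge f(j)/g(j)$ for all $j\le m$. Then $\mathcal M$ is infinite and $f/g\to\infty$ along it.

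For each $m\in\mathcal M$, fix a $(k,\ell)$-sequence with $n=f(m)$ distinct columns. Replace each term by $L_0$ consecutive copies of itself. The result is still a $(k,\ell)$-sequence. Let $A\subseteq\{0,1\}^m$ be its set of columns.

**Conventions.** In Sections 4–7, all data depend on $m$, which tends to infinity through an infinite subset of $\mathcal M$. We pass to further infinite subsets freely. In particular, a nonnegative quantity that is not $o(n)$ may be assumed to be $\Omega(n)$. Implied constants do not depend on $m$.

We record three properties. First,
$$m^k=o(n).\tag{3}$$

Second, $A$ has bounded VC-dimension. Indeed, restricting a $(k,\ell)$-sequence to fewer rows gives a $(k,\ell)$-sequence. Splitting a sequence on $j$ rows at all its cuts and applying the Sauer–Shelah bound gives
$$f(j)\le\left(1+(\ell-1)\binom jk\right)g(j).$$
If $A$ shatters $j$ rows, then $2^j\le f(j)$, which bounds $j$.

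Third, let $\rho$ be fixed, and let $Y$ be a $\rho$-random subset of any $Z\subseteq[m]$. By the definition of $\mathcal M$,
$$\mathbb E\big|A|_Y\big|\le\frac n{g(m)}\,\mathbb E\,g(|Y|)\le\frac n{g(m)}\sum_{i=0}^k\rho^i\binom mi=(\rho^k+o(1))n.\tag{4}$$

### Objects and systems

An *object of type $(s,r)$* on $Z$ is a pair $x=(\sigma,\Lambda)$. Here $\sigma$ is a cube on $Z$ with a set $S$ of $s$ free rows, and $\Lambda\subseteq Z\setminus S$ is a set of $r$ rows, called *labels*. The object *spans* the cube $\bigcup_{U\subseteq\Lambda}\sigma^U$ of dimension $s+r$. A cube of dimension $t$ is spanned by at most $3^t$ objects.

For a label $h\in\Lambda$, define the objects
$$\beta(x,h)=(\sigma^h,\Lambda\setminus\{h\}),\qquad x*h=(\sigma\cup\sigma^h,\Lambda\setminus\{h\}).$$
We call $\beta(x,h)$ the *base* of $x$ at $h$, and we say that $x*h$ is obtained by *absorbing* $h$. The following facts are immediate.

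- The base $\beta(x,h)$ and the row $h$ determine $x$.
- A given object of type $(s+1,r-1)$ equals $x*h$ for at most $2(s+1)$ pairs $(x,h)$.
- For distinct labels $e,h$, we have $\beta(x*h,e)=\beta(x,e)*h$.

A *system of type $(s,r)$*, where $s+r\le k$, consists of the following data for infinitely many $m\in\mathcal M$: a set $Z\subseteq[m]$, a set $X$ of objects of type $(s,r)$ on $Z$, and a set $B\subseteq\{0,1\}^Z$. We require:

**(S1)** $|X|=\Omega(n)$, $|B|=o(n)$, and all vectors of $B$ are within distance $O(1)$ of $A|_Z$.

**(S2)** For each $(\sigma,\Lambda)\in X$, we have $\sigma\subseteq A|_Z\cup B$, and $\sigma^U\subseteq B$ for every nonempty $U\subseteq\Lambda$.

By Lemma 4(d), the family $A|_Z\cup B$ has bounded VC-dimension. Each object of $X$ spans a cube in this family, and each of its bases spans a cube in $B$. Lemma 4(a) therefore gives
$$|X|=O(n),\qquad \big|\{\beta(x,h):x\in X,\ h\text{ a label of }x\}\big|=o(n).\tag{5}$$
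Absorbing one label in each of $\Omega(n)$ objects of a system gives a system of type $(s+1,r-1)$, with the same $Z$ and $B$.

We use two kinds of system that carry information about time.

- In a **heavy system**, each object $(\sigma,\Lambda)$ has $L_s$ pairwise disjoint *assigned intervals*, and $\sigma$ $L_s$-appears in each of them.
- In a **track system**, $r\ge1$, and each object $x=(\sigma,\Lambda)$ has a distinguished label $e(x)$ and an interval $I(x)$ in which $\sigma$ $L_s$-appears. The objects with a given base $\beta(x,e(x))$ form a *track*. The intervals within each track must be pairwise disjoint.

By thinning, to obtain a track system it suffices that every time lie in $O(1)$ intervals of each track. Whenever a construction produces the same object $O(1)$ times, we keep one copy with its accompanying data.

## 5. Track systems

**Proposition 8.** There is no track system of type $(s,r)$ with $s+r=k$.

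*Proof.* Suppose there is one. We use induction on $r$. By (5), there are $o(n)$ tracks. The objects in the track with base $(\gamma,\Lambda_0)$ have the form $(\gamma^e,\Lambda_0\cup\{e\})$, with distinct rows $e$. Order each track by its intervals.

**The case $r=1$.** Here $s=k-1$. Divide each track into groups of $k+1$ consecutive objects, discarding at most $k$ objects per track. This leaves $\Omega(n)$ groups. For each group, take the smallest interval $J$ containing its intervals. These intervals $J$ are disjoint within each track.

By Lemma 6(a), the base cube $\gamma$ appears in $J$. So does $\gamma^e$ for a label $e$ from the group. Hence $J$ shatters $S\cup\{e\}$, where $S$ is the set of free rows of $\gamma$.

Apply Lemma 7(a) to the base cubes with free rows $S$, and sum over $S$. The number of groups is at most $\ell m^k+2\ell\cdot o(n)$. This is $o(n)$ by (3), a contradiction.

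**The case $r\ge2$.** Put $L=L_{s+1}$. Discard the last $kL$ objects of each track, or the whole track if it is shorter. This removes $o(n)$ objects. For each remaining $x=(\sigma,\Lambda)$, let $J(x)$ be the smallest interval containing $I(x)$ and the next $kL$ intervals of its original track.

Write $e=e(x)$. The cube $\sigma$ $4L$-appears in $J(x)$, and $\sigma^e$ $L$-appears there by Lemma 6(a). Within a track, every time lies in at most $kL+1$ of the intervals $J(x)$.

Choose a second label $h=h(x)\ne e$. One of the following holds for $\Omega(n)$ objects, and we keep only those objects.

*(i) The cube $\sigma^h$ $L$-appears in $J(x)$.* Take the objects $x*h$, with distinguished label $e$ and interval $J(x)$. Their cubes $L$-appear in their intervals. The new base is $\beta(x,e)*h$, so each new track draws on at most $2(s+1)$ old tracks. Hence every time lies in $O(1)$ intervals of each new track.

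*(ii) The cube $\sigma^h$ does not $L$-appear in $J(x)$.* By Lemma 6(b), among the objects with a given base $\beta(x,h(x))$, every time lies in $O(1)$ intervals $J(x)$. Take the objects $x*e$, with distinguished label $h$ and interval $J(x)$. Their cubes $L$-appear in their intervals. The new base $\beta(x,h)*e$ determines $\beta(x,h)$ up to $2(s+1)$ choices. Again every time lies in $O(1)$ intervals of each new track.

In both cases, thinning gives a track system of type $(s+1,r-1)$. This contradicts the induction hypothesis. ∎

## 6. Clusters

Let $(Z,X,B)$ be a system and let $Y\subseteq Z$. Call an object $(\sigma,\Lambda)\in X$ with free rows $S$ *admissible* if $Y\cap(S\cup\Lambda)=\emptyset$. Two admissible objects lie in the same *cell* if they have the same $S$, the same $\Lambda$, and the same values on $Y\cup\Lambda$.

For a subset $q$ of a cell, let $V(q)$ be the set of non-free rows in which two members of $q$ differ. This set is disjoint from $Y\cup S\cup\Lambda$.

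**Lemma 9.** Suppose the system has type $(s,r)$ with $s+r\le k-1$. There is a constant $w$ such that, for all large $m$, there are a set $Y\subseteq Z$ and a collection $\mathcal Q$ of subsets of distinct cells, called *clusters*, with the following properties.

(a) The clusters together contain at least $|X|/2$ objects.

(b) Each cluster $q$ has a *centre* $c_q$. This is a cube with the same free rows as the members of $q$. It agrees with them on $Y\cup\Lambda$ and differs from each of them in at most $w$ rows.

(c) Each cluster satisfies $|q|>L_0$. If $s+r\le k-2$, it satisfies $|q|>L_0(1+|V(q)|)$.

*Proof.* Put $t=s+r$ and $\mathcal A=A|_Z\cup B$. Let $d\ge1$ be a constant bounding the VC-dimension of $\mathcal A$. Let $Y\subseteq Z$ be $\rho$-random, for a small constant $\rho$.

By Lemma 4(b), (4) and $|B|=o(n)$, every $j\le k-1$ satisfies
$$\mathbb EK_j(Y)\le(d/\rho)^j(\rho^k+o(1))n\le(d^k\rho+o(1))n.\tag{6}$$

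A cell is determined by the common restriction of its objects to $Y\cup S\cup\Lambda$. That restriction spans a cube in $\mathcal A|_{Y\cup S\cup\Lambda}$ with free rows $S\cup\Lambda$. So there are at most $3^tK_t(Y)$ cells.

Similarly, let $p$ be a cell and $y\in V(p)$. Two members of $p$ that differ in row $y$ together give a cube in $\mathcal A|_{Y\cup S\cup\Lambda\cup\{y\}}$ with free rows $S\cup\Lambda\cup\{y\}$. Therefore
$$\sum_{\text{cells }p}|V(p)|\le(t+1)3^tK_{t+1}(Y).$$

Take the coordinatewise majority of each cell as its centre, and discard objects in three stages.

1. Discard the inadmissible objects. Their expected number is at most $k\rho|X|$.

2. Discard the objects that differ from their centre in more than $w$ rows. The objects of $X$ with given $S$, $\Lambda$ and values on $\Lambda$ correspond to a subfamily of $\mathcal A|_{Z\setminus S}$. Applying Lemma 4(c) to each such subfamily shows that the expected loss is at most $d|X|/(\rho w)$.

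3. If the remainder of a cell violates (c), discard it. By the two counts above and (6), the expected loss is at most $(C_1\rho+o(1))n$, where $C_1$ is independent of $\rho$ and $w$. The bound on $K_{t+1}$ is needed only when $t+1\le k-1$.

Since $|X|=\Omega(n)$, we can choose $\rho$ small and then $w$ large so that the total expected loss is at most $|X|/2$ for large $m$. Fix $Y$ with at most this loss. The nonempty remainders of the cells are the required clusters. ∎

We will also use the following observation.

**Selection.** Let $Y\subseteq Z$. Suppose each of $\Omega(n)$ items prescribes, for $O(1)$ rows of $Z\setminus Y$, whether each row is to be kept or deleted. Then some $Z'$ with $Y\subseteq Z'\subseteq Z$ meets the prescriptions of $\Omega(n)$ items. To see this, keep each row of $Z\setminus Y$ independently with probability $1/2$.

## 7. Proof of Theorem 2

A heavy system of type $(0,0)$ exists. Take $Z=[m]$, $B=\emptyset$ and $X=\{(\{a\},\emptyset):a\in A\}$. Each column occurs at least $L_0$ times, and these times serve as its assigned intervals.

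Among all heavy systems, over all infinite subsets of $\mathcal M$, choose one whose type $(s,r)$ has $s$ as large as possible and, subject to that, $r$ as large as possible. Call it $(Z,X,B)$. We obtain a contradiction in every case. When $s<k$, write $L=L_{s+1}$, so that $L_s=4L$.

### Case 1: $s+r=k$

If $r=0$, the $2\ell$ disjoint assigned intervals of an object all shatter its set $S$ of $k$ free rows. This is impossible because $|P_S|\le\ell-1$.

If $r\ge1$, choose a label $h=h(x)$ of each object $x=(\sigma,\Lambda)$. Suppose that for $\Omega(n)$ objects, $\sigma^h$ $L$-appears in every assigned interval. Absorbing $h$ then gives a heavy system of type $(s+1,r-1)$, contradicting maximality.

Otherwise $\Omega(n)$ objects have an assigned interval $I(x)$ in which $\sigma^h$ does not $L$-appear. Make $h$ their distinguished label. Lemma 6(b) and thinning give a track system of type $(s,r)$, contradicting Proposition 8.

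### Case 2: $(s,r)=(k-1,0)$

Apply Lemma 7(b) for each set of $k-1$ free rows. This gives $|X|\le m^{k-1}(2\ell m+1)=o(n)$, contradicting (S1).

In all remaining cases $s+r\le k-1$. Take $Y$, $w$ and $\mathcal Q$ from Lemma 9.

### Case 3: $|\mathcal Q|=o(n)$

We construct a heavy system with one more label.

For an object $x$ in a cluster $q$, let $\Delta(x)$ be the set of rows in which it differs from $c_q$. This set is disjoint from $Y\cup S\cup\Lambda$, and the pair $(q,\Delta(x))$ determines $x$. Keep $\Omega(n)$ objects for which $|\Delta(x)|$ equals a fixed constant $w'\le w$.

Let $\Delta_i(x)$ consist of the $i$ smallest elements of $\Delta(x)$, and let $b_i$ be the number of distinct pairs $(q,\Delta_i(x))$. Then $b_0=o(n)$ and $b_{w'}=\Omega(n)$. Take the least $i$ for which $b_i$ is not $o(n)$. We may assume
$$b_{i-1}=o(n),\qquad b_i=\Omega(n).$$
Keep one object for each of the $b_i$ pairs, and let $h=h(x)$ be the largest element of $\Delta_i(x)$.

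By selection, there is $Z'$ with $Y\subseteq Z'\subseteq Z$ such that $\Omega(n)$ of these objects satisfy
$$S\cup\Lambda\subseteq Z',\qquad\Delta(x)\cap Z'=\Delta_i(x).$$
Replace each such $x=(\sigma,\Lambda)$ by
$$x'=(\sigma|_{Z'},\Lambda\cup\{h\}).$$
Note that $\sigma|_{Z'}=(c_q|_{Z'})^{\Delta_i(x)}$.

The object $x'$, together with the choice of $h$ among its labels, determines $S$, $\Lambda$ and the values on $Y\cup\Lambda$. It therefore determines $q$, then $\Delta_i(x)$, and then $x$. So there are $\Omega(n)$ distinct new objects.

Let $B'$ be the union of $B|_{Z'}$ and all the cubes
$$(\sigma|_{Z'})^{U\cup\{h\}}=(c_q|_{Z'})^{\Delta_{i-1}(x)\cup U},\qquad U\subseteq\Lambda.$$
Then $|B'|\le|B|+2^{s+r}b_{i-1}=o(n)$. Each added vector is within distance $r+1$ of $(A|_Z\cup B)|_{Z'}$, so (S1) holds. Property (S2) holds by construction.

The assigned intervals remain valid after restriction. We have a heavy system of type $(s,r+1)$, contradicting maximality.

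From now on we may assume $|\mathcal Q|=\Omega(n)$. Since $|X|=O(n)$, at least half of the clusters have size $O(1)$. Keep only these clusters. They satisfy $|V(q)|\le w|q|=O(1)$.

### Case 4: $|\mathcal Q|=\Omega(n)$ and $s+r\le k-2$

We construct a heavy system with one more free row.

Fix a cluster $q$. For $y\in V(q)$, call an interval *$y$-mixed* if it contains assigned intervals of two members of $q$ that differ in row $y$. Such an interval has at least two times, since both values occur in row $y$ within it.

We claim that some $y\in V(q)$ has $L$ pairwise disjoint $y$-mixed intervals. Suppose not. For each $y$, pierce the $y$-mixed intervals with at most $L-1$ times, and place cuts on both sides of each of these times. This uses at most $b=2(L-1)$ cuts, and no resulting phase is $y$-mixed.

All members of $q$ with an assigned interval in a given phase of $y$ therefore agree in row $y$. Give the phase their common value, or an arbitrary value if there are no such members. The members of $q$ are distinct on $V(q)$, and each has $4L>2b$ assigned intervals. Lemma 5(b) gives
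$$|q|\le2b|V(q)|+1\le L_0(1+|V(q)|).$$
This contradicts Lemma 9(c) and proves the claim.

Choose such a row $y=y(q)$ for each cluster. By selection, there is $Z'$ with $Y\subseteq Z'\subseteq Z$ such that $\Omega(n)$ clusters satisfy
$$S\cup\Lambda\subseteq Z',\qquad V(q)\cap Z'=\{y\}.$$
The cubes of the members of such a cluster restrict to exactly two cubes on $Z'$, and these differ only in row $y$. Their union $\sigma_q$ is a cube with free rows $S\cup\{y\}$. It $L$-appears in every $y$-mixed interval.

The object $(\sigma_q,\Lambda)$, together with the choice of $y$ among its free rows, determines $q$. So there are $\Omega(n)$ distinct objects of this form. With the set $B|_{Z'}$, they satisfy (S1) and (S2). They form a heavy system of type $(s+1,r)$, contradicting maximality.

### Case 5: $|\mathcal Q|=\Omega(n)$, $s+r=k-1$ and $r\ge1$

Fix a cluster $q$. Now call an interval *mixed* if it contains assigned intervals of two different members of $q$.

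There are $L$ pairwise disjoint mixed intervals. Otherwise at most $L-1$ times would meet all mixed intervals, and removing these times would leave at most $L$ gaps. Each member of $q$ has $4L$ disjoint assigned intervals, so one of them lies in a gap. Since $|q|>L$, some gap would be mixed, a contradiction. Fix $L$ disjoint mixed intervals for each cluster.

By selection, there is $Z'$ with $Y\subseteq Z'\subseteq Z$ such that $\Omega(n)$ clusters satisfy
$$S\cup\Lambda\subseteq Z',\qquad V(q)\cap Z'=\emptyset.$$
Keep these clusters. All members of $q$ restrict to the same object $x_q=(\sigma_q,\Lambda)$ on $Z'$, and different clusters give different objects. With $B|_{Z'}$, the objects $x_q$ form a system. The cube $\sigma_q$ $4L$-appears in every mixed interval of $q$.

Choose a label $h=h(q)$. Suppose that for $\Omega(n)$ clusters, $\sigma_q^h$ $L$-appears in all $L$ fixed intervals. Absorbing $h$ then gives a heavy system of type $(s+1,r-1)$, contradicting maximality.

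So $\Omega(n)$ clusters have a mixed interval $J(q)$ in which $\sigma_q^h$ does not $L$-appear. Keep these clusters. By Lemma 6(b), among those with a given base $\beta(x_q,h(q))$, every time lies in $O(1)$ intervals $J(q)$.

Choose two different members of $q$ with assigned intervals in $J(q)$, and a row $y=y(q)\in V(q)$ in which they differ. Apply selection again, now keeping all of $Z'$. This gives $Z''$ with $Z'\subseteq Z''\subseteq Z$ such that $V(q)\cap Z''=\{y\}$ for $\Omega(n)$ clusters.

For each of these clusters, the restrictions to $Z''$ of the two chosen cubes differ only in row $y$. Their union $\widehat\sigma_q$ is a cube with free rows $S\cup\{y\}$, and it $L$-appears in $J(q)$.

The objects $\widehat x_q=(\widehat\sigma_q,\Lambda)$ are distinct, since they restrict to the distinct objects $x_q$ on $Z'$. With $B|_{Z''}$, they form a system of type $(s+1,r)$. Give $\widehat x_q$ the distinguished label $h(q)$ and the interval $J(q)$.

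The base $\beta(\widehat x_q,h(q))$ restricts on $Z'$ to $\beta(x_q,h(q))$. Hence every time lies in $O(1)$ intervals of each new track. Thinning gives a track system of type $(s+1,r)$ with $(s+1)+r=k$. This contradicts Proposition 8.

The five cases are exhaustive. Therefore $f/g$ is bounded, which proves Theorem 2 and with it Theorem 1. ∎

## 8. Proof of Theorem 3

We apply the linear-algebra proof of the Sauer–Shelah lemma, which goes back to Frankl and Pach [7], along a binary subdivision of the times.

Delete the at most $(\ell-1)M$ marked columns as in Section 2. List the at most $(\ell-1)M$ pairs $(R,p)$ with $p\in P_R$ in order of the position of $p$. Split the sequence at the cut of every $M$th pair. This gives at most $\ell$ blocks, and for each block fewer than $M$ pairs have their cut inside it. It suffices to show that each block has at most
$$\sum_{i<k}\binom mi+2^{k+1}M\lceil\log_2M\rceil\tag{7}$$
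columns.

The cuts divide a block into at most $M$ intervals, none of which shatters a $k$-set. Make these the leaves of a binary tree of intervals of depth at most $\lceil\log_2M\rceil$. Each cut is inside at most $\lceil\log_2M\rceil$ nodes. So there are at most $M\lceil\log_2M\rceil$ pairs $(I,R)$ in which a node $I$ shatters a $k$-set $R$.

For $T\subseteq[m]$, define the real function $\xi_T(\tau)=\prod_{i\in T}(a_\tau)_i$ on the block. Since the columns are distinct, these functions span all functions on the block.

If an interval $I$ omits a pattern $\pi$ on $T$, then $\prod_{i\in T}((a_\tau)_i-1+\pi_i)$ vanishes on $I$. Expanding this identity and iterating gives:

**(∗)** On $I$, each $\xi_T$ is a linear combination of functions $\xi_{T'}$ such that $T'\subseteq T$ and $I$ shatters $T'$.

Let $E$ be the span of the following functions:

- $\xi_S$, for all $S$ with $|S|<k$;
- $\xi_S1_I$, whenever the parent of the node $I$ shatters a $k$-set $R$ and $S\subsetneq R$.

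The dimension of $E$ is at most (7).

We claim that $\xi_T1_I\in E$ whenever $|T|\ge k$ and the node $I$ shatters $T$. We argue upward from the leaves, where the claim is vacuous. Write $\xi_T1_I$ as a sum over the two children $I'$ of $I$, and apply (∗) on each child. Consider a resulting term $\xi_{T'}1_{I'}$. If $|T'|\ge k$, it lies in $E$ by induction. If $|T'|<k$, then $T'$ is a proper subset of a $k$-subset of $T$, which $I$ shatters, so the term is a generator of $E$. This proves the claim.

Finally, apply (∗) at the root. Together with the claim, it shows that every $\xi_T$ lies in $E$. Hence the number of columns in the block equals $\dim E$, which is at most (7). ∎
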